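\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\bC{\mathbf{C}}
\newcommand\calH{\mathcal{H}}
\newcommand\calL{\mathcal{L}}
\newcommand\calP{\mathcal{P}}
\newcommand\calS{\mathcal{S}}
\newcommand\calE{\mathcal{E}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Curved Minimizing Hypercones in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Simons' theorem on stable cones fails when the sheets of a cone remain attached to one another under deformation.

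We give two constructions. In the first, we add finitely many hyperplanes to the cone in $\R^4$ over any of Lawson's embedded surfaces, and prove that the union is the interface of an energy minimizing partition into immiscible fluids. For suitable Lawson surfaces the surface tensions can be taken to satisfy strict triangle inequalities. The second uses a change of sign under three successive reflections to produce an ambiently stable curved cone in $\R^6$.

All of these cones are smooth two-sided immersions away from the origin. This answers in the negative a question of Minter and Stanbury on the classification of ambiently stable cones. Four is the lowest dimension in which such examples can exist.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
By the theorems of Almgren \cite{Alm} and Simons \cite{Sim}, a stable minimal hypercone in $\R^{n+1}$, $3\le n\le 6$, with smooth two-sided link is flat. Curved minimizing cones appear in $\R^8$ \cite{BDG}, and this is the origin of the bound $n-7$ for the dimension of singular sets.

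For an immersed cone, that argument moves each sheet independently of the others. In many variational problems this is not allowed, because sheets which meet must stay together. The appropriate notion is then \emph{ambient stability}: the second variation of area is non-negative along the flow of every compactly supported vector field on $\R^{n+1}$.

The distinction is important in recent work of Minter and Stanbury \cite{MS}. They consider hypersurfaces which minimize area mod $p$ and whose classical singularities are all immersed, and prove that these are smooth two-sided immersions outside a set of dimension at most $n-3$. They expect the sharp bound to be $n-7$. In \cite[Remark 1.4]{MS} they observe that only ambient stability is available, and that the following question appears to be open.

\smallskip
\noindent\textbf{Question A.} \emph{Does Simons' classification hold for ambiently stable minimal hypercones in $\R^{n+1}$, $4\le n+1\le 7$, which are smooth two-sided immersions away from $0$?}
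\smallskip

A stronger form of the question concerns partitions of space into immiscible fluids, where the interface between phases $s$ and $s'$ costs $\sigma(s,s')$ per unit area \cite{AB,Whi,Leo}. These have polyhedral singular cones already in low dimensions, such as those in \cite{Tay,Bra,LM}, so the analogue of Simons' theorem would be a positive answer to the following.

\smallskip
\noindent\textbf{Question B.} \emph{Is every minimizing conical partition of $\R^{n+1}$, $n+1\le 7$, polyhedral?}
\smallskip

This is true in $\R^3$, simply because a smooth piece of a two-dimensional minimal cone is planar. To our knowledge, no curved example was known below dimension eight. The closest results we are aware of change the problem in other ways. Morgan \cite{Mor} showed that the cone over the Clifford torus minimizes an anisotropic integrand. Wang and Zhang \cite{WZ} recently constructed a non-flat stable cone in $\R^4$ whose link is a \emph{branched} immersion. In this paper the energy is isotropic and there are no branch points.

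\subsection{Main results}
We answer both questions in the negative.

Let $\bC\subset\R^4$ be the cone over the Clifford torus, or over any other of Lawson's embedded surfaces of positive genus \cite{Law}. By Simons' theorem $\bC$ is unstable. In Theorem \ref{thm:main} we find finitely many distinct hyperplanes $H_i$ such that $Z=\bC\cup H_1\cup\dots\cup H_N$, taken with multiplicity one, has the following properties:
\begin{itemize}
\item[(a)] $Z$ is the interface of a minimizing partition of $\R^4$, in which any two phases that share a face have surface tension $1$;
\item[(b)] no compactly supported diffeomorphism decreases the area of $Z$, and in particular $Z$ is ambiently stable.
\end{itemize}
For infinitely many of these surfaces we can also arrange that the sheets of $Z$ are pairwise transverse and that $\sigma$ satisfies strict triangle inequalities, which is the usual hypothesis in the regularity theory for immiscible fluids.

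Taking products with $\R^{n-3}$, we get minimizing partitions and ambiently stable hypersurfaces in $\R^{n+1}$ which have a curved tangent cone at each point of a set of dimension $n-3$. Thus the bound in \cite{MS} cannot be improved by appealing to a classification of ambiently stable cones.

These products are not immersions along $\{0\}\times\R^{n-3}$. Our second construction, Theorem \ref{thm:six}, gives an ambiently stable curved cone in $\R^6$ which is a smooth two-sided immersion everywhere except at the origin. It consists of ten copies of the cone over $S^2\times S^2$ together with some hyperplanes.

\subsection{Comments}
The first construction is loosely motivated by, and the second resembles, the idea used by Franceschini, Mazzeo and Minter \cite{FMM}, following Taubes and Wu \cite{TW}. They solve a Dirichlet problem on one cell of a reflection tiling and continue the solution by odd reflection. The Dirichlet spectrum of the cell, rather than the spectrum of the whole sphere, then governs the problem. Moreover, an odd number of reflections can change a sign, and this removes the lowest mode.

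In \cite{FMM} the symmetry is a restriction on the class of functions. It cannot be imposed on competitors in a variational problem; here additional sheets enforce analogous conditions. In Section \ref{sec:min}, hyperplanes through the edges of a Lawson cell hold those edges in place, and the cell behaves as if it had Dirichlet data. In Section \ref{sec:six}, the mirrors of a reflection group tie a cone to its own images, one of which is the original cone with the opposite normal.

To pass from stability to minimality we use paired calibrations, due to Lawlor and Morgan \cite{LM} and Brakke \cite{Bra}, and allow them a divergence of a favorable sign, as De Philippis and Paolini \cite{DPP} did for the Simons cone. The new point is that the field attached to the curved sheet has divergence of the wrong sign, but only in a region which a competitor cannot alter without also displacing many hyperplanes.

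We should be clear about what is not proved. Our cones are not claimed to minimize mod $p$, and the $n-7$ conjecture of \cite{MS} in that class remains open. We do not treat soap films, where \emph{all} pairs of phases have the same tension. The links in our examples are connected as sets, but the domains of the immersions are disconnected. Finally, we do not have examples in $\R^5$ or $\R^7$ whose only non-immersed point is the origin.

\section{Minimizing Examples}\label{sec:min}

\subsection{Setup}
Let $\sigma$ be a metric on a finite set $\calS$. A \emph{partition} of $\R^{n+1}$ is a map $u\in BV_{\rm loc}(\R^{n+1};\calS)$, and its energy in a ball $B$ is
\[
\calE_\sigma(u;B)=\int_{J_u\cap B}\sigma(u^+,u^-)\,d\calH^n,
\]
where $J_u$ is the jump set and $u^\pm$ are the traces. A partition $u^*$ is \emph{$\sigma$-minimizing} if $\calE_\sigma(u^*;B)\le\calE_\sigma(u;B)$ for every ball $B$ and every partition $u$ which agrees with $u^*$ outside a compact subset of $B$.

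We next recall Lawson's surfaces. Fix integers $k,l\ge2$ and divide $\R^4=\C^2$ into the simplicial cones
\[
T_{ab}=\Big\{\tfrac{a\pi}{k}\le\arg z_1\le\tfrac{(a+1)\pi}{k},\quad \tfrac{b\pi}{l}\le\arg z_2\le\tfrac{(b+1)\pi}{l}\Big\}.
\]
We call $T_{ab}$ a \emph{cell} if $a+b$ is even. The union of the cells is $\{\operatorname{Im}z_1^k\cdot\operatorname{Im}z_2^l\ge0\}$. A cell $T$ is generated by unit vectors $P_1,P_2\in\C\times\{0\}$ and $Q_1,Q_2\in\{0\}\times\C$. Writing
\[
x=p_1P_1+p_2P_2+q_1Q_1+q_2Q_2,
\]
we have $T=\{p_1,p_2,q_1,q_2\ge0\}$.

Lawson \cite{Law} solves the Plateau problem for the geodesic quadrilateral $P_1Q_1P_2Q_2\subset S^3$ and extends the solution by reflection across its edges. The result is a smooth closed embedded minimal surface $\Sigma=\xi_{k-1,l-1}\subset S^3$ of genus $(k-1)(l-1)$. It is the union of the discs $D_T=\Sigma\cap T$ over all cells $T$. Each $D_T$ is a least area disc, hence stable with fixed boundary, and its interior lies in the interior of $T$. For $k=l=2$ this is the Clifford torus.

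Let $\bC$ be the cone over $\Sigma$, and $\nu$ a unit normal. The cone contains the union $\calL$ of the $kl$ two-dimensional planes $\R e^{ia\pi/k}\times\R e^{ib\pi/l}$. We write
\[
r=|x|,\qquad d(x)=\dist(x,\calL),
\]
and note that $\dist(x,\bC)\le d(x)\le r$.

\begin{defn}
Given distinct hyperplanes $H_i=\ker\ell_i$, $1\le i\le N$, let $Z=\bC\cup H_1\cup\dots\cup H_N$. Define
\[
u^*=(u^*_0,\dots,u^*_N):\R^4\setminus Z\to\{\pm1\}^{N+1}
\]
as follows: $u_0^*=1$ precisely on the side of $\bC$ into which $\nu$ points, and $u_i^*=\sgn\ell_i$ for $i\ge1$. The set of phases $\calS$ is the image of $u^*$. For $0\le\eta<1$ and distinct $s,s'\in\calS$, put
\[
\sigma_\eta(s,s')=\eta+(1-\eta)\,\#\{i:s_i\ne s_i'\}.
\]
\end{defn}

Each $\sigma_\eta$ is a metric. If $\eta>0$, then $\sigma_\eta(s,s'')<\sigma_\eta(s,s')+\sigma_\eta(s',s'')$ for any three distinct phases. Exactly one component of $u^*$ jumps at $\calH^3$-almost every point of $Z$, so $\calE_{\sigma_\eta}(u^*;B)=\calH^3(Z\cap B)$.

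\begin{theorem}\label{thm:main}
For all $k,l\ge2$ there are distinct hyperplanes $H_1,\dots,H_N$ through $0$ such that:
\begin{enumerate}
\item[(i)] $u^*$ is $\sigma_0$-minimizing;
\item[(ii)] $\calH^3(\Phi(Z)\cap B)\ge\calH^3(Z\cap B)$ for every ball $B$ and every diffeomorphism $\Phi$ of $\R^4$ equal to the identity outside a compact subset of $B$.
\end{enumerate}
If $k$ and $l$ are odd, the hyperplanes can be chosen so that in addition:
\begin{enumerate}
\item[(iii)] every $H_i$ is transverse to $\bC\setminus\{0\}$, and $u^*$ is $\sigma_\eta$-minimizing for all sufficiently small $\eta>0$.
\end{enumerate}
\end{theorem}

The link of $Z$ is the image of a smooth two-sided minimal immersion of the disjoint union of $\Sigma$ and $N$ spheres, and $\Sigma$ is not totally geodesic. So (ii) answers Question A, while (i) and (iii) answer Question B.

In the rest of this section, constants depend only on $k$ and $l$ unless stated otherwise. We will use Hoffman's inequality \cite{Hof}: if $K=\{\ell_1,\dots,\ell_m\ge0\}$ is a convex polyhedral cone, then $\dist(x,K)\le C_K\max_j\max(-\ell_j(x),0)$. It implies that for any two such cones,
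\begin{equation}\label{hoffman}
\dist(x,K\cap K')\le C_{K,K'}\big(\dist(x,K)+\dist(x,K')\big).
\end{equation}

\subsection{A single cell}
We first show that the part of $\bC$ in a cell is a graph, and so can be calibrated.

\begin{lemma}\label{lem:graph}
For each cell $T$ there are an open cone $U_T\supset T\setminus\{0\}$ and a smooth unit vector field $Y_T$ on $U_T$, homogeneous of degree $0$, such that
\[
\Div Y_T=0,\qquad Y_T=\nu\ \text{ on }\bC\cap U_T,\qquad Y_T(x)\cdot x\ne0\ \text{ on }U_T\setminus\bC.
\]
\end{lemma}

\begin{proof}
Let $e=P_1+P_2-Q_1-Q_2$ and $\varphi=\nu\cdot e$. Then $\Delta_\Sigma\varphi+|A|^2\varphi=0$, where $A$ is the second fundamental form of $\Sigma$ in $S^3$.

We claim that $\varphi\neq0$ on $\partial D_T$. At $P_1$ the tangent hyperplane of $\bC$ is spanned by $P_1,Q_1,Q_2$, so it does not contain $e$. At an interior point of the edge $P_1Q_1$, it is spanned by $P_1$, $Q_1$ and the inward conormal of $D_T$. Since $D_T\subset T$, this conormal equals $\alpha P_2+\beta Q_2$ modulo $P_1,Q_1$, with $\alpha,\beta\ge0$. But $e$ equals $P_2-Q_2$ modulo $P_1,Q_1$, so again $e$ is not tangent. The other vertices and edges are treated in the same way.

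Replacing $e$ by $-e$ if necessary, we have $\varphi>0$ on $\partial D_T$. The negative part $\psi$ of $\varphi|_{D_T}$ then vanishes on the boundary and satisfies $\int|\nabla\psi|^2=\int|A|^2\psi^2$. Stability of $D_T$ gives $\int|\nabla\psi|^2\ge\int(|A|^2+2)\psi^2$, so $\psi=0$. By the strong maximum principle, $\varphi>0$ on $D_T$.

Let $\Pi:\R^4\to\R^4/\R e$ be the projection. The linear form $p_1+p_2+q_1+q_2$ vanishes on $e$, and its level set $1$ cuts $\Pi(T)$ in a parallelogram $R$. Since $\varphi>0$, the map which $\Pi$ induces on rays is a local diffeomorphism from a neighborhood of $D_T$ in $\Sigma$ to the plane of $R$. It sends $D_T$ into $R$, and $\partial D_T$ homeomorphically onto $\partial R$. By a degree count it is a bijection from $D_T$ to $R$. It is therefore injective on some open neighborhood $D'$ of $D_T$ in $\Sigma$, on which we may assume $\varphi>0$.

The translates by $te$, $t\in\R$, of the punctured cone over $D'$ thus foliate an open cone containing $T\setminus\{0\}$. Put $Y_T(y+te)=\nu(y)$ for $y$ in the punctured cone over $D'$. The leaves are minimal, so $\Div Y_T=0$. Also $Y_T(y+te)\cdot(y+te)=t\,\nu(y)\cdot e$, which is non-zero for $t\neq0$. Finally, take $U_T$ to be a conical neighborhood of $T\setminus\{0\}$ so small that $\Sigma\cap U_T\subset D'$.
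\end{proof}

For the Clifford cone $\{x_1x_2=x_3x_4\}$ and the positive orthant, $Y_T$ is the unit normal to the level sets of $(x_1x_2-x_3x_4)/(x_1+x_2+x_3+x_4)$.

Different cells can meet along $\C\times\{0\}$ or $\{0\}\times\C$, away from $\bC$. We trim them to prevent this. On $D_T$ the function $q_1+q_2$ vanishes only at $P_1$ and $P_2$. Near $P_1$, the functions $q_1,q_2$ are coordinates on $\Sigma$ and $p_2=O(q_1^2+q_2^2)$, and similarly at the other vertices. Hence there is $\kappa\in(0,1)$ such that
\[
q_1+q_2\ge\kappa\min(p_1,p_2),\qquad p_1+p_2\ge\kappa\min(q_1,q_2)\qquad\text{on }\bC\cap T .
\]
We call the four convex polyhedral cones
\begin{equation}\label{piece}
T\cap\{q_1+q_2\ge\kappa p_i\}\cap\{p_1+p_2\ge\kappa q_j\},\qquad i,j\in\{1,2\},
\end{equation}
the \emph{pieces} of $T$. Let $\widetilde T$ be their union, and $\calP=\bigcup_T\widetilde T$. Then
\begin{equation}\label{trim}
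\bC\subset\calP,\qquad \widetilde T\cap\widetilde T'\subset\calL\quad\text{for distinct cells }T,T'.
\end{equation}
To see the second statement, note that $T\cap T'$ lies in $\calL$, in $\C\times\{0\}$ or in $\{0\}\times\C$. The set $\widetilde T$ meets the last two planes only in the rays through $P_1,P_2,Q_1,Q_2$, and these rays lie in $\calL$.

\subsection{A vector field for each sheet}
We now patch together the fields $Y_T$.

\begin{prop}\label{prop:curved}
There are $\gamma,C_0>0$ and a locally Lipschitz vector field $a_0$ on $\R^4\setminus\{0\}$, homogeneous of degree $0$, such that:
\begin{enumerate}
\item[(i)] $|a_0|\le1$, $a_0=\nu$ on $\bC$, and $|\Div a_0|\le C_0/r$;
\item[(ii)] $\Div a_0=0$ on the open set $G=\{x:\dist(x,\calP)<\gamma\,d(x)\}$;
\item[(iii)] if $|a_0(x)|=1$ and $a_0(x)\cdot x=0$, then $x\in\bC$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth field $\bar\nu$ on $\R^4\setminus\{0\}$, homogeneous of degree $0$, with $\bar\nu=\nu$ on $\bC$ and $|\bar\nu|<1$ elsewhere. Let $\theta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On $\R^4\setminus\calL$ define
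\[
\chi_T(x)=\theta\Big(\frac{\dist(x,\widetilde T)}{\gamma\,d(x)}\Big).
\]
Suppose $x\notin\calL$ lies in the supports of both $\chi_T$ and $\chi_{T'}$, with $T\ne T'$. Applying \eqref{hoffman} to the nearest pieces and using \eqref{trim}, we get $d(x)\le C\gamma\,d(x)$. So if $\gamma$ is small, the supports are disjoint in $\R^4\setminus\calL$. Since $d\le r$, we may also assume that the support of $\chi_T$ meets $S^3$ in a relatively compact subset of $U_T$. Fix such a $\gamma$ and set
\[
a_0=\bar\nu+\sum_T\chi_T\,(Y_T-\bar\nu)\ \text{ off }\calL,\qquad a_0=\nu\ \text{ on }\calL\setminus\{0\}.
\]
The smooth fields $Y_T$ and $\bar\nu$ agree on $\bC\cap U_T$. Hence on the support of $\chi_T$,
\[
|Y_T-\bar\nu|\le C\dist(x,\bC)/r\le C\,d(x)/r,\qquad |\nabla\chi_T|\le C/d(x).
\]
It follows that $a_0$ is continuous on $\R^4\setminus\{0\}$ and $|\nabla a_0|\le C/r$. At each point off $\calL$, $a_0$ is a convex combination of $\bar\nu$ and at most one $Y_T$. This gives (i). Near each point of $G$, $a_0$ equals some $Y_T$, which gives (ii). If $x\notin\bC$ and $|a_0(x)|=1$, then $\chi_T(x)=1$ for some $T$, so (iii) follows from Lemma \ref{lem:graph}.
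\end{proof}

A hyperplane is calibrated by a constant field. We need a better field, which detects that displacing the hyperplane near $\calL$ has a definite cost. The next lemma is a calibration version of the Hardy and trace inequalities.

\begin{lemma}\label{lem:flat}
Let $H=\ker\ell$ with $|\ell|=1$. There is a locally Lipschitz field $a_H$ on $\R^4\setminus\{0\}$, homogeneous of degree $0$, such that $a_H=\nabla\ell$ on $H$, $|a_H|<1$ off $H$, and
\begin{equation}\label{flat}
\sgn\ell(x)\,\Div a_H(x)\ \ge\ \frac{1}{16\,kl\,r}\left(\frac{\ell(x)^2}{\ell(x)^2+d(x)^2}\right)^{3/2}\qquad\text{off }H.
\end{equation}
\end{lemma}

\begin{proof}
Let $L$ be one of the planes in $\calL$. Since $L^\perp$ is two-dimensional, there are orthonormal coordinates in which $\ell=x_1$ and $e_2\in L^\perp$. Then $|x_2|\le\dist(x,L)$. With $\rho=(x_1^2+x_2^2)^{1/2}$ and $x'=(0,x_2,x_3,x_4)$, define
\[
V=\frac{x'}{r^2}+\frac{x_2}{2\rho r}\,e_2,\qquad a^L=\Big(1-\frac{x_1^2}{32r^2}\Big)e_1+\frac{x_1}{8}\,V .
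\]
This field is locally Lipschitz away from $0$ and equals $e_1$ on $H$. We have $V\perp e_1$ and $|V|\le 3/(2r)$. So, with $t=|x_1|/(8r)\le1/8$,
\[
|a^L|^2\le(1-2t^2)^2+\tfrac94t^2\le1-t^2.
\]
Next,
\[
\Div V=\frac{3}{r^2}-\frac{2|x'|^2}{r^4}+\frac{x_1^2}{2\rho^3r}-\frac{x_2^2}{2\rho r^3}\ \ge\ \frac1{2r^2}+\frac{x_1^2}{2\rho^3r},
\qquad
\Big|\partial_1\frac{x_1^2}{32r^2}\Big|\le\frac{|x_1|}{16r^2}.
\]
Therefore $\sgn(x_1)\Div a^L\ge|x_1|^3/(16\rho^3r)$. Let $a_H$ be the average of the fields $a^L$ over the $kl$ planes in $\calL$. For the plane nearest to $x$ we have $\rho^2\le\ell(x)^2+d(x)^2$, and the other planes make non-negative contributions. This proves \eqref{flat}.
\end{proof}

\subsection{Choosing the hyperplanes}
We want each point outside $G$ to be separated from each point of $\bC$ by many hyperplanes, with a margin comparable to $d$. It is essential that the margin does not deteriorate as the number of hyperplanes grows.

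\begin{prop}\label{prop:sep}
There is $\lambda>0$ with the following property. For every integer $M\geq 1$ there is a finite family of hyperplanes such that, whenever $x\notin G\cup\calL$ and $z\in\bC$, at least $M$ distinct members of the family can be written as $\ker\ell'$ with
\begin{equation}\label{sep}
|\ell'|=1,\qquad \ell'(x)\le-\lambda\,d(x),\qquad \ell'(z)\ge0.
\end{equation}
If $k$ and $l$ are odd, all the hyperplanes can be chosen transverse to $\bC\setminus\{0\}$.
\end{prop}

\begin{proof}
Consider the finitely many triples $(K,L,\ell)$ in which $K$ is a piece of a cell $T$, $L$ is a plane in $\calL$, and $\ell\geq0$ is one of the inequalities defining $K$, normalized by $|\ell|=1$. Put
\[
F=K\cap L\cap\ker\ell .
\]
The plane $L$ is the intersection of two hyperplanes, each having $T$ on one side. Hence $F$ is a face of $K$, of dimension at most $2$. Let $F^\perp$ be the space of linear forms vanishing on $F$, and let $\Lambda\subset F^\perp$ be the convex cone of those which are non-negative on $K$. Since $F$ is a face, $\Lambda$ has non-empty interior in $F^\perp$. Moreover $\ell\in\Lambda$ and $\dim F^\perp\ge2$.

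Given $\eps>0$, we can therefore choose $M$ pairwise non-proportional unit forms $\ell'$ in the interior of $\Lambda$ with $|\ell'-\ell|\le\eps$. Our family consists of the kernels of these forms, for all triples. We show that it works for an $\eps$ independent of $M$.

Let $x\notin G\cup\calL$ and $z\in\bC$. By \eqref{trim}, $z$ lies in some piece $K$. Then
\[
\delta:=\dist(x,K)\ge\gamma\,d(x)>0.
\]
By Hoffman's inequality, one of the unit forms defining $K$ satisfies $-\delta\le\ell(x)\le-c\delta$. Let $L$ be the plane in $\calL$ nearest to $x$. For the triple $(K,L,\ell)$, \eqref{hoffman} gives
\[
\dist(x,F)\le C\big(\delta+d(x)+|\ell(x)|\big)\le C_1\delta .
\]
Each of the $M$ forms $\ell'$ chosen for this triple is non-negative at $z$. As $\ell'-\ell$ vanishes on $F$,
\[
\ell'(x)\le\ell(x)+\eps\dist(x,F)\le(-c+\eps C_1)\,\delta .
\]
So \eqref{sep} holds with $\eps=c/(2C_1)$ and $\lambda=c\gamma/2$.

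Now let $k$ and $l$ be odd. It suffices to show that $\ker\ell'$ is transverse to $\bC\setminus\{0\}$ for almost every $\ell'$ in the interior of $\Lambda$. By Sard's theorem, this holds at all points of $\bC$ outside the span of $F$ for almost every $\ell'\in F^\perp$. That settles the case $F=\{0\}$. If $F$ is a ray, we need only exclude in addition the tangent hyperplanes at the two points where its span meets $\Sigma$.

Suppose finally that $F$ is two-dimensional, so that it spans $L$. After relabelling, $L=\{p_2=q_2=0\}$. The two extra inequalities in \eqref{piece} are strict on the relative interior of $F$. Hence the interior of $\Lambda$ consists of the forms $\alpha p_2+\beta q_2$ with $\alpha,\beta>0$.

Write $L=\R e^{ia\pi/k}\times\R e^{ib\pi/l}$ and $z_1e^{-ia\pi/k}=s+iy$. Then $p_2$ is a non-zero multiple of $y$, and
\[
\operatorname{Im}z_1^k=(-1)^a\,y\,\big(ks^{k-1}+O(y^2)\big).
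\]
Since $k$ is odd, the last factor is positive for small $y$, whatever the sign of $s\neq0$. The same applies to $z_2$ and $q_2$. Thus near every point of $L$ with $z_1z_2\ne0$, the union of the cells coincides with one and the same of the two sets $\{\pm p_2q_2\ge0\}$. It contains $T$, so this set is $\{p_2q_2\ge0\}$. The tangent hyperplane of $\bC$ at such a point is therefore contained in $\{p_2q_2\ge0\}$, and by continuity this is true on all of $L\setminus\{0\}$. The hyperplane $\{\alpha p_2+\beta q_2=0\}$ is not contained in this set, so it is transverse to $\bC$ along $L\setminus\{0\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
With $C_0$ from Proposition \ref{prop:curved} and $\lambda$ from Proposition \ref{prop:sep}, fix $M$ such that
\begin{equation}\label{M}
\frac{M}{16\,kl}\Big(\frac{\lambda^2}{1+\lambda^2}\Big)^{3/2}\ge C_0 .
\end{equation}
Let $H_1,\dots,H_N$ be the hyperplanes given by Proposition \ref{prop:sep}, chosen transverse to $\bC\setminus\{0\}$ when $k,l$ are odd. Write $H_i=\ker\ell_i$ with $|\ell_i|=1$, and let $a_i=a_{H_i}$.

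\smallskip
\emph{Step 1: the pointwise bound.} We claim that, for every non-empty $I\subset\{0,\dots,N\}$ and every choice of signs,
\begin{equation}\label{norm}
\Big|\sum_{i\in I}\pm a_i(x)\Big|\le\eta+(1-\eta)\,\#I\qquad\text{for all }x\ne0 .
\end{equation}
Here $\eta=0$ in general, and $\eta$ may be any sufficiently small positive number when $k,l$ are odd.

For $\eta=0$ this follows from $|a_i|\le1$. Suppose that $k,l$ are odd and that $|a_i(x)\pm a_j(x)|=2$ for some $i<j$. Then the two vectors are parallel and of unit length. In particular $x\in H_j$, and $a_j(x)$ is normal to $H_j$. If $i\ge1$, the same holds for $H_i$, contradicting $H_i\ne H_j$. If $i=0$, then $a_0(x)\cdot x=0$, so $x\in\bC$ by Proposition \ref{prop:curved}(iii). This contradicts transversality.

By homogeneity and compactness, there is $\eta'\in(0,1)$ with $|a_i\pm a_j|\le2-\eta'$ for all $i\ne j$. Grouping the terms in pairs, the left side of \eqref{norm} is at most $\#I-\eta'\lfloor\#I/2\rfloor$. This gives \eqref{norm} for $0<\eta\le\eta'/2$.

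\smallskip
\emph{Step 2: integration by parts.} Let $u=(u_0,\dots,u_N)$ be a partition with values in $\calS$ which agrees with $u^*$ outside a compact subset of $B$. If $n_u$ is the normal to $J_u$, then $Du_i=(u_i^+-u_i^-)\,n_u\,\calH^3|_{J_u}$. So \eqref{norm} gives
\[
\calE_{\sigma_\eta}(u;B)\ge\frac12\sum_{i=0}^N\int_Ba_i\cdot Du_i .
\]
Equality holds for $u^*$, since on the $i$-th sheet $a_i$ is the unit normal pointing into $\{u_i^*=1\}$. The fields $a_i$ are bounded, continuous away from $0$, and satisfy $|\nabla a_i|\le C/r$. We may therefore integrate by parts, after cutting off near the origin, to obtain
\begin{equation}\label{parts}
\calE_{\sigma_\eta}(u;B)-\calE_{\sigma_\eta}(u^*;B)\ \ge\ \int_B\ \sum_{i:\,u_i(x)\ne u_i^*(x)}u_i^*(x)\,\Div a_i(x)\,dx .
\end{equation}

\smallskip
\emph{Step 3: the integrand in \eqref{parts} is non-negative.} Fix $x\notin Z$ at which all the $a_i$ are differentiable. By \eqref{flat}, each term with $i\ge1$ is non-negative. The term with $i=0$ is absent if $u_0(x)=u_0^*(x)$, and it vanishes if $x\in G$. So assume that $x\notin G$ and $u_0(x)\ne u_0^*(x)$.

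By the definition of $\calS$, there is a point $y\notin Z$ with $u(x)=u^*(y)$. Then $x$ and $y$ lie on opposite sides of $\bC$, so the open segment between them contains a point $z\in\bC$. Consider the $M$ hyperplanes $H_i=\ker\ell'$ which Proposition \ref{prop:sep} provides for $x$ and $z$. Since $\ell'(x)<0\le\ell'(z)$, we have $\ell'(y)>0$. Hence
\[
u_i(x)=u_i^*(y)\ne u_i^*(x),
\]
so all $M$ of these indices occur in the sum. For each of them $|\ell_i(x)|\ge\lambda\,d(x)$. By \eqref{flat} and \eqref{M}, together they contribute at least $C_0/r$. The term with $i=0$ is at least $-C_0/r$, and so the sum is non-negative.

\smallskip
This proves (i) and (iii). For (ii), apply (i) to $u=u^*\circ\Phi^{-1}$, whose energy in $B$ is $\calH^3(\Phi(Z)\cap B)$.\qed

\begin{corollary}
For every $n\ge3$, the conclusions of Theorem \ref{thm:main} on minimality hold for $Z\times\R^{n-3}\subset\R^{n+1}$. This hypersurface has a non-polyhedral tangent cone at every point of $\{0\}\times\R^{n-3}$, and is a smooth two-sided immersion elsewhere.
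\end{corollary}

\begin{proof}
Extend $u^*$ and the fields $a_i$ to be independent of the new variables. In Step 2, cut off near $\{0\}\times\R^{n-3}$, which has codimension four. Steps 1 and 3 are unchanged.
\end{proof}

\section{An Example in Dimension Six}\label{sec:six}

The cone over $S^2\times S^2$ in $\R^6$ contains no linear subspace of dimension four, so it has no edges to hold in place. We use instead the change of sign described in the introduction.

For each of the twenty subsets $I\subset\{1,\dots,6\}$ with three elements, let
\[
q_I=\sum_{i\in I}x_i^2-\sum_{i\notin I}x_i^2,\qquad \bC_I=\{q_I=0\},\qquad \nu_I=\frac{\nabla q_I}{2r}.
\]
The link $\Sigma_I$ of $\bC_I$ is a product of two $2$-spheres of radius $1/\sqrt2$. The cone is minimal, with unit normal $\nu_I$ and $|A|^2=4/r^2$.

Call $I$ and $J$ \emph{adjacent}, written $I\sim J$, if $J=(I\setminus\{a\})\cup\{b\}$ for some $a\in I$ and $b\notin I$. In this case reflection across either of the hyperplanes $H_{ab}^\pm=\{x_a=\pm x_b\}$ exchanges $\bC_I$ and $\bC_J$. Three such reflections lead from $I$ to its complement $I^c$, and
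\begin{equation}\label{twist}
\bC_{I^c}=\bC_I,\qquad\nu_{I^c}=-\nu_I .
\end{equation}

\begin{theorem}\label{thm:six}
Consider the minimal cone in $\R^6$ formed by the ten distinct cones $\bC_I$, each with multiplicity one, and the thirty hyperplanes $H_{ab}^\pm$, each with integer multiplicity $M$. If $M$ is sufficiently large, this cone is ambiently stable.
\end{theorem}

\begin{proof}
Let $X\in C_c^\infty(\R^6;\R^6)$. Put $f_I=X\cdot\nu_I$ on $\bC_I$, and let $g_H$ be the normal component of $X$ on each of the hyperplanes $H$. The second variation along the flow of $X$ is
\[
\frac12\sum_I\int_{\bC_I}\Big(|\nabla f_I|^2-\frac{4f_I^2}{r^2}\Big)+M\sum_H\int_H|\nabla g_H|^2 .
\]
On each ray we use Hardy's inequality $\int_0^\infty (f')^2r^4\,dr\ge\frac94\int_0^\infty f^2r^2\,dr$. This reduces the theorem to an inequality on the links: for every smooth $X:S^5\to\R^6$,
\begin{equation}\label{link}
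\sum_I\int_{\Sigma_I}\Big(|\nabla f_I|^2-\frac74f_I^2\Big)\,dm_I\ \ge\ -C\sum_H\|g_H\|_{H^1(H\cap S^5)}^2,
\end{equation}
where $m_I$ is the normalized volume measure and $C$ is an absolute constant.

Write $f_I=c_I+h_I$, where $c_I$ is the mean of $f_I$, and let
\[
e_I=\int_{\Sigma_I}\Big(|\nabla h_I|^2-\frac74h_I^2\Big)\,dm_I .
\]
The first non-zero eigenvalue of $\Sigma_I$ is $4$, so $e_I\ge0$. The left side of \eqref{link} is $\sum_I(e_I-\frac74c_I^2)$, and our task is to control the constants $c_I$.

By \eqref{twist}, $c_{I^c}=-c_I$, and so $\sum_Ic_I=0$. The relation $\sim$ defines the Johnson graph $J(6,3)$. This graph is connected and regular of degree $9$, with adjacency eigenvalues $9,3,-1,-3$ (see \cite{BH}). Summing over unordered pairs, we get
\begin{equation}\label{gap}
6\sum_Ic_I^2\le\sum_{I\sim J}(c_I-c_J)^2 .
\end{equation}

Fix $I$ and $J=(I\setminus\{a\})\cup\{b\}$. We define a probability measure $\mu=\mu_{IJ}$ on $\Sigma_I\cap\Sigma_J$. Take $x_a=t/\sqrt2$ and $x_b=\pm t/\sqrt2$, with $t$ uniform in $[-1,1]$ and both signs equally likely. Given $t$, let the two coordinates indexed by $I\cap J$, and the two indexed by $(I\cup J)^c$, be independent and uniform on circles of radius $\sqrt{(1-t^2)/2}$. This definition is symmetric in $I$ and $J$.

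Expand $h_I$ in products of spherical harmonics on the two factors of $\Sigma_I$. A product has zero $\mu$-integral unless both factors are zonal, about the axes $x_a$ and $x_b$ respectively. In terms of Legendre polynomials $\mathsf P_j$, the orthonormal zonal products are
\[
\sqrt{(2i+1)(2j+1)}\;\mathsf P_i(\sqrt2x_a)\,\mathsf P_j(\sqrt2x_b),
\]
with eigenvalue $2i(i+1)+2j(j+1)$. The $\mu$-integral of this function is $1$ if $i=j$ is even, and $0$ otherwise. By the Cauchy--Schwarz inequality,
\begin{equation}\label{mean}
\mu(h_I)^2\le e_I\sum_{j=2,4,\dots}\frac{1}{4j(j+1)-\frac74}\le e_I\sum_{j=2,4,\dots}\frac1{4(j^2-1)}=\frac{e_I}8 .
\end{equation}

Next let $\delta_{IJ}=\mu(f_I-f_J)$. On $\Sigma_I\cap H_{ab}^\pm$ we have
\[
f_I-f_J=2(x_aX_a-x_bX_b)=2x_a(X_a\mp X_b),
\]
and hence $|f_I-f_J|\le2|g_H|$ with $H=H_{ab}^\pm$. In the sphere $H\cap S^5$, the slice on which $t=\sqrt2x_a$ is fixed is a $3$-sphere of radius $s=\sqrt{1-t^2}$, and the corresponding part of $\mu$ is uniform on a Clifford torus in this slice. The volume measure of $H\cap S^5$ is a constant times $s^2\,dt$ times the normalized measure on the slice. Applying the scaled trace inequality on each slice, and then Hardy's inequality at the two poles of this $4$-sphere, we find
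\begin{equation}\label{delta}
\delta_{IJ}^2\le C\sum_{H=H_{ab}^\pm}\int_{H\cap S^5}\Big(|\nabla g_H|^2+\frac{g_H^2}{s^2}\Big)\le C\sum_{H=H_{ab}^\pm}\|g_H\|^2_{H^1(H\cap S^5)} .
\end{equation}

Finally, $c_I-c_J=\delta_{IJ}-\mu(h_I)+\mu(h_J)$. By \eqref{mean},
\[
(c_I-c_J)^2\le4\delta_{IJ}^2+\tfrac83\big(\mu(h_I)^2+\mu(h_J)^2\big)\le4\delta_{IJ}^2+\tfrac13(e_I+e_J).
\]
Each $I$ has nine neighbors, so \eqref{gap} gives $6\sum_I c_I^2\le3\sum_I e_I+4\sum_{I\sim J}\delta_{IJ}^2$. Therefore
\[
\sum_I\Big(e_I-\frac74c_I^2\Big)\ge\sum_I(e_I-2c_I^2)\ge-\frac43\sum_{I\sim J}\delta_{IJ}^2 .
\]
Together with \eqref{delta}, this proves \eqref{link}.
\end{proof}

The link of this cone is a smooth two-sided minimal immersion of a disjoint union of ten copies of $S^2\times S^2$ and $30M$ copies of $S^4$. So the answer to Question A is also negative in $\R^6$.

\end{document}
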